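\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\def\D{\mathbb{D}}\def\E{\mathbb{E}}\def\P{\mathbb{P}}\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}
\def\cG{\mathcal{G}}\def\cL{\mathcal{L}}\def\cA{\mathcal{A}}\def\cD{\mathcal{D}}\def\cE{\mathcal{E}}
\def\pa{\partial}\def\ha{\widehat}\def\til{\widetilde}\def\no{\noindent}
\DeclareMathOperator{\Ree}{Re}\DeclareMathOperator{\Imm}{Im}\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Exact Formulas for the Radial and Two-point\\ Green's Functions of SLE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $\kappa\in(0,8)$ we compute the Green's function of radial SLE$_\kappa$ and the two-point Green's function of chordal SLE$_\kappa$. Each is a convergent sum, over $k\in\Z$, of an explicit ratio of double gamma functions times a series given by a three-term recursion. Both results come from a formula for the law of the conformal radius of the complement of the curve. We also find this law, and the constant in the Green's function, for whole-plane SLE$_\kappa$.
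\end{abstract}

\section{Introduction}
This paper computes the normalized probability that a radial SLE curve passes through a given point, and that a chordal SLE curve passes through two given points.

For $\kappa<8$, the SLE$_\kappa$ curve $\gamma$ has dimension $d=1+\kappa/8$ \cite{Bef}. The counterpart of the length of a lattice path is the natural parametrization \cite{LS}, which equals the $d$-dimensional Minkowski content \cite{LR1}. Its moments are integrals of Green's functions. Remove $\gamma$ from the domain, and let $\Upsilon(z)$ be the conformal radius at $z$ of the component that contains $z$. The Green's functions are
$$G(z_1,\dots,z_n)=\lim_{\epsilon_1,\dots,\epsilon_n\downarrow0}\ \prod_{j=1}^n\epsilon_j^{d-2}\ \P[\Upsilon(z_j)\le\epsilon_j,\ 1\le j\le n].$$
For chordal SLE and $n\le2$, using Euclidean distance instead only changes a constant factor \cite{LR1}.

The chordal one-point function is elementary \cite{RS}. The chordal two-point function exists by a theorem of Lawler and Werness \cite{LW}. Lawler and Rezaei \cite{LR2} determined it up to constants, and pointed out that its exact form is unknown. Existence and sharp bounds for all $n$ are due to Rezaei and Zhan \cite{RZ1,RZ2}. For radial SLE, Alberts, Kozdron and Lawler \cite{AKL} proved that the one-point function exists, and computed it only for $\kappa=4$. Mackey and Zhan \cite{MZ} proved multipoint upper bounds for radial and whole-plane SLE.

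We treat the radial one-point function and the chordal two-point function together. In both there are two marked points $0$ and $z=re^{i\theta}\ne0$ in the unit disc $\D$, and $N$ marked boundary points $e^{i\theta_j}$, with $N=1$ or $N=2$. Put
$$b=\frac\kappa4,\qquad x_j=\theta-\theta_j,\qquad H_j=\frac{1-r^2}{|1-re^{ix_j}|^2}.$$
Let $\cG$ be the double gamma function of (\ref{eq:barnes}), which satisfies $\cG(x+b)=\Gamma(x)\cG(x)$. Write $\cG(x\pm y)=\cG(x+y)\cG(x-y)$. For $k\in\Z$ define
\begin{equation}\label{eq:K}
K_k=\frac{2(-1)^{Nk}}{b\,\Gamma(3-b)\cG(1)^2}\,
\frac{\cG(\frac b2\pm bk)\,\cG(1+\frac b2\pm bk)\,\cG(\frac{N+b}2\pm b(k+\omega))\,\cG(1+\frac{N+b}2\pm b(k+\omega))}{\cG(\frac N2+b\pm b(2k+\omega))\,\cG(\frac N2+1\pm b\omega)}.
\end{equation}
These constants multiply the \emph{blocks}
$$\Psi_k=r^{2b(k^2+\omega k)}\Big(e^{ik(x_1+\dots+x_N)}+\sum_{n\ge1}r^np_n(x)\Big).$$
The $p_n$ are trigonometric polynomials. They depend on a parameter $a$ and are given by the explicit recursion (\ref{eq:rec}), taken with $\nu=1$. The parameter $\omega$ is a regulator. Single terms may have poles at $\omega=0$ or at rational $\kappa$, and these cancel within finite groups of terms. The symbol $\sum^*$, defined in Section \ref{sec:ell}, means that we let $\omega\to0$ in each group and sum in increasing powers of the elliptic nome. The existence of these limits is part of each theorem.

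\begin{theorem}\label{thm:radial}
Let $\kappa\in(0,8)$, $N=1$ and $a=1/2$. The Green's function of radial SLE$_\kappa$ in $\D$ from $e^{i\theta_1}$ to $0$ is
$$G(z)=|z|^{d-2}H_1^{-1/2}\sideset{}{^*}\sum_{k\in\Z}K_k\Psi_k,\qquad z\in\D\setminus\{0\}.$$
\end{theorem}

If $\kappa$ is irrational, one may simply put $\omega=0$ here. Then $p_n=\sum_lp_{n,l}e^{ilx}$, with $p_{0,l}={\bf 1}_{l=k}$, $p_{-1,l}=0$ and
\begin{align*}
(\tfrac{2n}\kappa+k^2-l^2)p_{n,l}={}&(\tfrac{2n-4}\kappa+k^2+l^2)p_{n-2,l}\\
&-(l-\tfrac12)(l-\tfrac12+\tfrac2\kappa)p_{n-1,l-1}-(l+\tfrac12)(l+\tfrac12-\tfrac2\kappa)p_{n-1,l+1}.
\end{align*}
The first terms of $\Psi_0$ and $\Psi_{\pm1}$ contribute $K_0r^{d-2}\big(1+\frac{8-\kappa}{2\kappa-4}r\cos x+\frac{2K_1}{K_0}r^{\kappa/2}\cos x\big)$, where
$$\frac{K_1}{K_0}=\frac{2^{-\kappa}\sqrt\pi\,\Gamma(1+b)\Gamma(2+b)\Gamma(\frac12-b)}{\Gamma(1-b)\Gamma(2-b)\Gamma(\frac12+b)\Gamma(\frac12+2b)}.$$
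At $\kappa=2$ the two poles cancel and leave a term $r\log r$. At $\kappa=4$ we have $K_0=2/\pi$ and $K_1=0$, in agreement with the formula of \cite{AKL}, which reads $G=\frac2\pi(H_1/r)^{1/2}$ in our normalization.

By conformal covariance, the next theorem gives the two-point function for any pair of points in any simply connected domain.

\begin{theorem}\label{thm:chordal}
Let $\kappa\in(0,8)$, $N=2$ and $a=1/2$. The two-point Green's function of chordal SLE$_\kappa$ in $\D$ from $e^{i\theta_1}$ to $e^{i\theta_2}$ is
$$G(0,z)=G(0)\,|z|^{d-2}(H_1H_2)^{-1/2}\sideset{}{^*}\sum_{k\in\Z}K_k\Psi_k,\qquad z\in\D\setminus\{0\},$$
where $G(0)=2|\sin\frac{\theta_1-\theta_2}2|^{8/\kappa-1}/\int_0^\pi\sin^{8/\kappa}x\,dx$ is the known one-point function.
\end{theorem}

Both formulas are residues of the Mellin transform of $\Upsilon(z)$, which we compute in full. With an auxiliary parameter $\nu$, equal to $1$ for SLE, let
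\begin{equation}\label{eq:lambda}
\lambda=-2a(ba+\nu-b),
\end{equation}
\begin{equation}\label{eq:C}
\begin{split}
C_k={}&\frac{(-1)^{Nk}\,\cG(2\nu-b)\,\cG(b-ba\pm bk)\,\cG(\nu+ba\pm bk)}{\cG(\nu)^2\,\cG(b-2ba)\,\cG(2\nu-b+2ba)}\\
&\times\frac{\cG(\frac N2+b-ba\pm b(k+\omega))\,\cG(\frac N2+\nu+ba\pm b(k+\omega))}{\cG(\frac N2+b\pm b(2k+\omega))\,\cG(\frac N2+\nu\pm b\omega)}.
\end{split}
\end{equation}

\begin{theorem}\label{thm:crad}
Let $\kappa\in(0,8)$ and $\nu=1$, and let $a\in\mathbb C$ satisfy $\Ree\lambda>d-2$.
\begin{itemize}
\item[a)] For radial SLE$_\kappa$ to $0$ $(N=1)$, and for two-sided radial SLE$_\kappa$ through $0$ $(N=2)$,
$$\E[\Upsilon(z)^\lambda]=|z|^\lambda\prod_jH_j^{-a}\sideset{}{^*}\sum_{k\in\Z}C_k\Psi_k.$$
\item[b)] For whole-plane SLE$_\kappa$ from $\infty$ to $0$, we have $\E[\Upsilon(z)^\lambda]=C_0|z|^\lambda$ and $G(z)=K_0|z|^{d-2}$, with $N=1$ and $\omega=0$.
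\end{itemize}
\end{theorem}

In the language of conformal field theory these are bootstrap formulas. The constants have the form of the three-point constants of critical loop models, for which see Ang, Cai, Sun and Wu \cite{ACSW} and \cite{3pt}. We do not claim that form as new. In particular, the three-point constant of the SLE loop in \cite{ACSW} is the counterpart of $K_0$ for $N=2$. Related disc two-point functions, for loop models and for the conformal loop ensemble, are studied in \cite{Dow,JSW}. Our results concern the whole Green's function of an SLE curve, with all its coefficients and with convergence throughout the disc. We do not treat larger numbers of points.

The proof does not use Liouville quantum gravity. The Mellin transform solves a parabolic equation in which $r$ is the time. Its initial values at $r=1$ are known, and we need its expansion at $r=0$. We add a force point at $z$, of strength $\nu-1$, which repels the curve. For large $\nu$ two things become available. First, a diagonal operator relates the solutions for two values of $a$, which gives a shift of $a$ by $4N/\kappa$. Second, when $a$ is a negative integer the solution is a Selberg-type integral. For irrational $\kappa$ these facts determine the expansion, and we return to $\nu=1$ by analyticity.

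Several ingredients have precedents. The use of two incommensurate shifts is due to Teschner \cite{Tes}. The integrals are those of Dotsenko and Fateev \cite{DF}; see \cite{Dub1} for their use in SLE. For $N=1$, the diagonal operator is a version of the Euler transforms of the quantum Painlev\'e VI equation \cite{Nag}. The elliptic variables follow \cite{Zam,FLNO}.

Section 2 sets up the equation and the blocks. Section 3 studies the boundary $r=1$ and connects the equation with SLE. Sections 4 and 5 find the coefficients, and Section 6 proves convergence. The main theorems are proved in Section 7.

\section{Preliminaries}
\subsection{General notation}
Throughout, $N\in\{1,2\}$, $b=\kappa/4$ and $g=1/b>1/2$. We write $X\lesssim Y$ if $X\le CY$ for a constant $C$. Let $\cG(x)=G(gx;g)$, where $G(\cdot\,;\cdot)$ is the double gamma function of Barnes \cite{Bar}. It is entire in $x$ and analytic in $g$, its zeros are the points $-m-nb$ with integers $m,n\ge0$, and
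\begin{equation}\label{eq:barnes}
\cG(b)=1,\qquad\cG(x+b)=\Gamma(x)\cG(x),\qquad\cG(x+1)=(2\pi)^{\frac{g-1}2}g^{\frac12-gx}\Gamma(gx)\cG(x).
\end{equation}
By Selberg's formula, the integral of $\prod_l\xi_l^{\alpha-1}(1-\xi_l)^{\beta-1}\prod_{i<l}(\xi_l-\xi_i)^{2b}$ over $0<\xi_1<\dots<\xi_n<1$ is
\begin{equation}\label{eq:selberg}
I_n(\alpha,\beta)=\frac{\cG(\alpha+nb)\,\cG(\beta+nb)\,\cG(b+nb)\,\cG(\alpha+\beta+(n-1)b)}{\Gamma(b)^n\,\cG(\alpha)\,\cG(\beta)\,\cG(\alpha+\beta+(2n-1)b)}.
\end{equation}

Solutions of our equations are $2\pi$-periodic and symmetric in $x=(x_j)$. The \emph{diagonal} is the set $x_1=x_2$, and is empty if $N=1$. Put
$$X_j=e^{ix_j},\qquad D_j=|1-rX_j|^2,\qquad S_j=(1-r^2)/\sqrt{D_j}\in[1-r,2].$$
Primes on $D_j$ denote derivatives in $x_j$. We have
\begin{equation}\label{eq:D}
(D')^2=2(1+r^2)D-D^2-(1-r^2)^2,\qquad D''=1+r^2-D,\qquad r\pa_rD=D-(1-r^2),
\end{equation}
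\begin{equation}\label{eq:cot}
(D_1-D_2)\cot\tfrac{x_1-x_2}2=D_1'+D_2',\qquad(D_1'-D_2')\cot\tfrac{x_1-x_2}2=D_1''+D_2''.
\end{equation}

\subsection{The differential equation}
Let
$$\cL_j=\frac\kappa2(\pa_j^2+i\omega\pa_j)+\sum_{l\ne j}\cot\tfrac{x_j-x_l}2\,(\pa_j-\pa_l)+\frac{D_j'}{D_j}\Big(2(\nu-1)\pa_j+\sum_l\pa_l\Big)+H_j\,r\pa_r.$$
For $\nu=1$ and $\omega=0$, this is the generator of $(r,x)$ under the radial Loewner flow grown from $e^{i\theta_j}$. The curve is radial SLE$_\kappa$ if $N=1$, and radial SLE$_\kappa(2)$ if $N=2$. Under this flow the logarithm of the conformal radius at $z$ has derivative $-H_j^2$. Recall that two-sided radial SLE is this SLE$_\kappa(2)$ curve, followed by a chordal SLE$_\kappa$ from $0$ to the other boundary point.

Write $\cD_j=\pa_j^2+g\sum_{l\ne j}\cot\frac{x_j-x_l}2\,\pa_j$. By (\ref{eq:cot}),
$$\cL:=\frac g2\sum_jD_j\cL_j=\frac{Ng}2(1-r^2)r\pa_r+\sum_j\Big[D_j(\cD_j+i\omega\pa_j)+g(\nu-\tfrac N2)D_j'\pa_j\Big].$$
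So the equations $\cL_j\Phi=\lambda H_j^2\Phi$ imply
\begin{equation}\label{eq:Phi}
\cL\Phi=\frac{g\lambda}2\sum_jS_j^2\,\Phi,
\end{equation}
which is parabolic in the direction of decreasing $r$.

\begin{lemma}\label{lem:gauge}
Let $a,\nu,\omega$ be complex, let $\lambda$ be given by (\ref{eq:lambda}), and put $a'=a+g(\nu+\frac N2-1)$. The substitution
\begin{equation}\label{eq:gauge}
\Phi=\Big(\frac r{1-r^2}\Big)^\lambda\prod_jH_j^{-a}\,\Psi
\end{equation}
turns (\ref{eq:Phi}) into the following equation, which we call $\mathbf S(a,a')$:
\begin{equation}\label{eq:Psi}
\frac{Ng}2(1-r^2)r\pa_r\Psi+\sum_j\Big[D_j(\cD_j+i\omega\pa_j)+(a+a'-(N-1)g)D_j'\pa_j+aa'D_j''+ia\omega D_j'\Big]\Psi=0.
\end{equation}
If $s=a+a'+g-1-Ng/2$, then multiplication by $\prod_jH_j^{-s}$ maps solutions of $\mathbf S(a,a')$ to solutions of $\mathbf S(a-s,a'-s)$.
\end{lemma}
\begin{proof}
By (\ref{eq:D}) and (\ref{eq:cot}), $\cL(\prod D_j^a)/\prod D_j^a$ is the sum over $j$ of
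$$-a(a+g\nu-1)S_j^2+aa'D_j''+ia\omega D_j'+a(a+g\nu-1)(1+r^2)-Nga\,r^2.$$
The first term equals $\frac{g\lambda}2S_j^2$. The last two are cancelled by the factor $r^\lambda(1-r^2)^{-\lambda-Na}$. The first order terms change by $2aD_j'\pa_j$. This gives (\ref{eq:Psi}). The last claim holds because $a-s=1-g\nu-a$ gives the same $\lambda$ as $a$.
\end{proof}

\subsection{Jack polynomials and blocks}
Let $\mathcal H$ be the space of symmetric $L^2$ functions of $x$, with weight $1$ if $N=1$ and $|X_1-X_2|^{2g}$ if $N=2$. It has the orthogonal basis of Jack polynomials $J_\mu$, indexed by nonincreasing $\mu\in\Z^N$. For $N=1$, $J_\mu=X_1^\mu$. For $N=2$ and $n=\mu_1-\mu_2$,
$$J_\mu=(X_1X_2)^{(\mu_1+\mu_2)/2}\,\frac{n!}{(g)_n}\,C_n^{g}(\cos\tfrac{x_1-x_2}2),$$
where $C_n^g$ is the Gegenbauer polynomial. Its three-term recurrence gives
$$\sum_j(X_j+X_j^{-1})J_\mu=J_{\mu+e_1}+J_{\mu-e_2}+\frac{n(n+2g-1)}{(n+g)(n+g-1)}(J_{\mu+e_2}+J_{\mu-e_1}),$$
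where the last term is absent if $n=0$. The operator $\cA_\omega=-\sum_j(\cD_j+i\omega\pa_j)$ is diagonal:
$$\cA_\omega J_\mu=\tfrac{Ng}2E_\mu J_\mu,\qquad E_\mu=\frac{2b}N\sum_j(\mu_j^2+\omega\mu_j)+\mu_1-\mu_N.$$
We write $\cA=\cA_0$, and use the index $k$ for $\mu=(k,\dots,k)$. Put $y^*=1+(N-1)g-y$.

\begin{lemma}\label{lem:matrix}
Equation (\ref{eq:Psi}) has the form
\begin{equation}\label{eq:matrix}
\tfrac{Ng}2(1-r^2)r\pa_r\Psi=\big[(1+r^2)\cA_\omega-r\cE\big]\Psi.
\end{equation}
The matrix of $\cE$ is obtained from that of $\sum_j(X_j+X_j^{-1})$ as follows. With $c=\mu_j-(j-1)g$, multiply the entry from $\mu$ to $\mu+e_j$ by $(c+a)(c+a'+\omega)$, and the entry from $\mu+e_j$ to $\mu$ by $(c+a^*)(c+a'^*+\omega)$.
\end{lemma}
\begin{proof}
Let $M_0=\sum X_j$, $M_1=-i\sum X_j\pa_j$, $M_2=-\sum X_j\cD_j$ and $g'=(N-1)g$. The part of $\cE$ that raises the degree is $M_2+(a+a'+\omega-g')M_1+a(a'+\omega)M_0$. Differentiation gives
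$$[\cA,M_0]=2M_1+(1+g')M_0,\qquad[\cA,M_1]=2M_2+(1-g')M_1.$$
From $\mu$ to $\mu+e_j$ the eigenvalue of $\cA$ changes by $2c+1+g'$. So the entries of $M_1$ and $M_2$ are those of $M_0$ times $c$ and $c(c+g')$. This gives the first factor. The part that lowers the degree is obtained by $x\mapsto-x$, which replaces $\omega$ by $-\omega$ and $c$ by $-c-1-g'$.
\end{proof}

Call $(\kappa,\omega)$ \emph{generic} if $\kappa$ is irrational and $\omega\notin\R$. Since $N\le2$, the numbers $\sum\mu_j$ and $\sum\mu_j^2$ determine $\mu$. So for generic parameters no two of the $E_\mu$ differ by an integer. The block $\Psi_k=r^{E_k}\sum_{n\ge0}r^np_n$ is then the formal solution of (\ref{eq:matrix}) defined by $p_{-1}=0$, $p_0=J_k$ and
\begin{equation}\label{eq:rec}
\big[\tfrac{Ng}2(E_k+n)-\cA_\omega\big]p_n=\big[\tfrac{Ng}2(E_k+n-2)+\cA_\omega\big]p_{n-2}-\cE p_{n-1}.
\end{equation}

We regard (\ref{eq:matrix}) as a system of ordinary differential equations for the coefficients $\psi_\mu(r)$ of $\Psi$. Let $\mathcal H^m$ be the space with norm $\|(1+\cA)^{m/2}\cdot\|$.

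\begin{lemma}\label{lem:system}
\begin{itemize}
\item[a)] A locally bounded function which solves (\ref{eq:Psi}) off the diagonal solves the system (\ref{eq:matrix}).
\item[b)] Given data in $\mathcal H^m$ at $r'<1$, the system has a unique solution on $(0,r']$ which is locally bounded in some $\mathcal H^{m'}$. For $r<r'$ it lies in every $\mathcal H^{m'}$ and depends continuously on the data. It is $O(r^{-C})$ as $r\to0$.
\item[c)] Each $\psi_\mu$ has an asymptotic expansion at $0$ in terms $r^{E_{\mu'}+n}(\log r)^l$ with $n\ge\sum_j|\mu_j-\mu_j'|$. These terms are the residues of $r^{-s}\ha\psi_\mu(s)$, where $\ha\psi_\mu(s)=\int_0^{1/2}r^{s-1}\psi_\mu\,dr$.
\end{itemize}
\end{lemma}
\begin{proof}
a) Test the equation against $J_\mu$, cut off within distance $\epsilon$ of the diagonal. The error is $O(\epsilon^{2g-1})$, which tends to $0$.

b) Let $B$ be the operator on the right of (\ref{eq:matrix}). Since $D_j\ge(1-r')^2$, integration by parts gives $\Ree\langle Bf,f\rangle\ge c\|\cA^{1/2}f\|^2-C\|f\|^2$. In the orthonormal basis, $B$ connects only neighboring indices, with entries $O(1+|\mu|^2)$. Conjugation by $(1+\cA)^{m/2}$ changes these entries by $O(1+|\mu|)$. So the same inequality holds in each $\mathcal H^m$, and the claims follow from the usual energy estimates.

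c) The equation for $\psi_\mu$ expresses $r\psi_\mu'-E_\mu\psi_\mu$ as a combination of $\psi_\mu$ and its neighbors, with analytic coefficients that vanish at $r=0$. Start from the bound $O(r^{-C})$ and integrate repeatedly.
\end{proof}

The system expresses $(s+E_\mu)\ha\psi_\mu(s)$ through $\psi_\mu(1/2)$, $\ha\psi_\mu(s+2)$ and $\ha\psi_{\mu\pm e_j}(s+1)$. Consider a family of solutions with a common bound $Cr^{-C}$ on $(0,1/2]$. If it depends continuously or holomorphically on parameters, then so does $\ha\psi_\mu$, away from the points $-E_{\mu'}-n$. The same is then true of the sum of the residues inside any contour that avoids these points.

For generic parameters there are no logarithms. The expansion is then determined by the \emph{amplitudes} $A_\mu$, where $A_\mu$ is the coefficient of $r^{E_\mu}$ in $\psi_\mu$. Multiplying $\Psi$ by a power of $\prod H_j$ or of $1-r^2$ does not change the amplitudes.

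We also need the integral of Kadell \cite{Kad} in its form on the torus \cite[Chapter 12]{For}. If $\Ree(\alpha+\beta)<0$ and $f_{\alpha,\beta}=\prod_j(1-X_j)^{-\alpha}(1-X_j^{-1})^{-\beta}$, then $\langle f_{\alpha,\beta},J_\mu\rangle$ equals a number depending only on $\mu$ and $g$, times
\begin{equation}\label{eq:kadell}
w_\mu(\alpha,\beta)=\prod_{j=1}^N\frac{(-1)^{\mu_j}\,\Gamma(1-\alpha-\beta+(j-1)g)}{\Gamma(1-\alpha-\mu_j+(j-1)g)\,\Gamma(1-\beta+\mu_j+(N-j)g)}.
\end{equation}

\subsection{Elliptic coordinates}\label{sec:ell}
For $|q|<1$, real $u$ and $\zeta=e^{iu}$, define $r(q)$ and $x(u,q)$ by
\begin{equation}\label{eq:ell}
r=4q\prod_{n\ge1}\Big(\frac{1+q^{4n}}{1+q^{4n-2}}\Big)^4,\qquad e^{ix}=\zeta\prod_{n\ge1}\Big(\frac{(1+q^{4n-3}/\zeta)(1+q^{4n-1}\zeta)}{(1+q^{4n-3}\zeta)(1+q^{4n-1}/\zeta)}\Big)^2.
\end{equation}
For $q\in(0,1)$, the second formula is the conformal map from $\{q<|\zeta|<1\}$ onto $\D\setminus[0,r]$. With $\vartheta=(\sum_{n\in\Z}q^{2n^2})^2$, Jacobi's formulas give
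\begin{equation}\label{eq:jacobi}
(\pa_ux)^2=\vartheta^2D,\qquad q\,dr/dq=\vartheta^2r(1-r^2).
\end{equation}
For complex $q\ne0$, $e^{ix}$ is an elliptic function of degree two on $\mathbb C^*/q^{4\Z}$, invariant under $\zeta\mapsto q^2/\zeta$. So on $|\zeta|=1$ it is finite, nonzero and injective, with nonzero derivative.

We now define $\sum^*C_k\Psi_k$ at $\kappa_0\in(0,8)$. Keep $a$ fixed and let $(\kappa,\omega)\to(\kappa_0,0)$ through generic values. For each real $s$, only finitely many terms of $\sum_kC_k\Psi_k$ have an exponent tending to $s$. We will show that their sum tends to $r^s$ times a polynomial in $\log r$ and the $X_j^{\pm1}$. These limits form a formal series $F$. Substitute $r=r(q)$ and $x_j=x(u_j,q)$, and expand in $q$. Then $\sum^*$ is the limit, as $L\to\infty$, of the sum of the terms $q^s(\log q)^l$ with $s<R_L$. Here $R_L$ is a maximum point of
$$\prod_{|k|\le L}|\sin\pi(R-\kappa_0k^2/2)|,\qquad R\in[\kappa_0L^2/2,\ \kappa_0L^2/2+1].$$
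This choice keeps the cuts away from nearly equal exponents. The definition for $K_k$ is the same.

\section{Boundary estimates}
Fix real $\nu_0\ge1$, and let $\cL^0$ be $\cL$ with $\nu=\nu_0$ and $\omega=0$. It generates a diffusion $(r_\tau,x_\tau)$ in which $r_\tau$ is deterministic and $1-r_\tau$ is of order $e^{-Ng\tau}$. The diffusion does not hit the diagonal, since near it $x_1-x_2$ behaves like a Bessel process of dimension $1+2g>2$.

\begin{lemma}\label{lem:stable}
There are $\epsilon,c>0$ with the following property. Let $\eta_j,v$ be bounded smooth complex functions with $|\eta_j|\le\epsilon$ and $\Ree v\le\epsilon$. Let $\Phi$ be the bounded solution of
$$\Big(\cL^0+\sum_j\eta_j\sqrt{D_j}\,\pa_j+v\Big)\Phi=0,\qquad r<r',$$
with continuous data $f$ at $r'$, where $|f|\le\sum_jS_j$. Then for each $r_1<1$ we have $|\Phi|\lesssim r^{-C}(1-r')^c$, uniformly for $r\le r_1<r'$.
\end{lemma}
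\begin{proof}
Fix $0<p<\min(\frac12,2g-1)$ and let $r\ge1/2$. First leave out the cotangent terms of $\cL^0$. By (\ref{eq:D}), $\cL^0S_j^p/S_j^p$ is bounded, and as $D_j\to0$ it equals
$$-\tfrac p2\big[(4-S_j^2)(g\nu_0-1-\tfrac p2)+2\big]+o(1).$$
The bracket is at least $\min(2,4g-2-2p)>0$. Where $D_j$ is bounded below, $S_j^p\lesssim(1-r^2)^p$.

If $N=2$, the cotangent terms of $\cL^0(S_1^p+S_2^p)$ add up to $g\cot\frac{x_1-x_2}2\,(\varphi(x_1)-\varphi(x_2))$, where $\varphi=-\frac p2D'S^p$. Since $(D')^2\le4D$, the derivative $\varphi'=-\frac p2S^p(D''-\frac p2(D')^2/D)$ is negative for small $D$. Hence $\varphi'\le C(1-r^2)^p$ everywhere, and the cotangent terms satisfy the same upper bound.

Finally, $\cL^0(1-r^2)^p=-Ngpr^2(1-r^2)^p$. So for a large constant $M$, the function $V=\sum_jS_j^p+M(1-r^2)^p$ satisfies $\cL^0V\le-c_1V$ with $c_1>0$. Therefore $\E\sum_jS_j^2\lesssim e^{-c_1\tau}$ at time $\tau$.

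By the Girsanov and Feynman--Kac formulas, $\Phi=\E[W_\tau f(x_\tau)]$, where $r_\tau=r'$ and $\E|W_\tau|^2\le e^{C\epsilon\tau}$. For small $\epsilon$ the Cauchy--Schwarz inequality gives the claim. The time spent in $r<1/2$ contributes the factor $r^{-C}$.
\end{proof}

Let $\mathcal U$ be the connected set of real pairs $(\nu,a)$ with $\nu\ge1$ and $\lambda\ge0$. Lemma \ref{lem:stable} applies to (\ref{eq:Phi}) for $(\nu,a,\omega)$ in a complex neighborhood of $\mathcal U\times\{0\}$. Let $\Phi^{r'}$ be the solution with data $1$ at $r'=r_\tau$. Its derivative in $\tau$ is the solution with data $-\frac{g\lambda}2\sum S_j^2$, which is exponentially small. So
$$\Phi^a:=\lim_{r'\uparrow1}\Phi^{r'}$$
exists, and is $O(r^{-C})$ as $r\to0$. The convergence is locally uniform in the parameters. Thus $\Phi^a$ is holomorphic in $(\nu,a,\omega)$, and jointly continuous in these and $\kappa$. By Lemma \ref{lem: stable-alias}\label{lem: stable-alias}, \emph{any data of the form $1+O(\sum S_j)$ give the same limit}. Let $\Psi^a$ correspond to $\Phi^a$ under (\ref{eq:gauge}), and let $A_\mu(a)$ be its amplitudes.

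We now connect $\Phi^a$ with SLE. Let $\P$ be the law of the curve in Theorem \ref{thm:crad}a), and put $Y=\Upsilon(z)/(1-r^2)\le1$.

\begin{lemma}\label{lem:SLE}
\begin{itemize}
\item[a)] $\P[Y\le\epsilon]\lesssim(\epsilon/r)^{2-d}$, and $Y\to1$ in probability, uniformly, as $\sum_jS_j\to0$.
\item[b)] As $\epsilon\to0$, $\epsilon^{d-2}\P[\Upsilon(z)\le\epsilon]$ tends to $G(z)$ if $N=1$, and to $G(0,z)/G(0)$ if $N=2$.
\item[c)] If $\nu=1$, $\omega=0$ and $a$ is near $0$, then $\Phi^a=\E[Y^\lambda]$ off the diagonal.
\end{itemize}
\end{lemma}
\begin{proof}
Let $N=2$, and let $\P_\delta$ be chordal SLE conditioned on $\Upsilon(0)\le\delta$. We first show that the law of $Y$ under $\P_\delta$ converges to its law under $\P$. Let $T_\delta$ be the time at which the conformal radius at $0$ reaches $\delta$. Up to $T_\delta$, the density of $\P_\delta$ with respect to $\P$ is proportional to $\sin^{1-8/\kappa}$ of the angle process \cite[Section 2]{LW}. The transition density of this process converges, uniformly in ratio, to a multiple of $\sin^{8/\kappa}$. So these densities are uniformly integrable, and their conditional expectations at each fixed $T_{\delta'}$ tend to $1$.

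For $\lambda\ge0$, the chordal conditional expectation of $Y^\lambda$ is a bounded continuous function of the current conformal radius and angle at $z$. The first arm of two-sided radial SLE is continuous up to $0$ \cite{Law}. So under $\P$, the value of this function at $T_\delta$ converges to $\E[Y^\lambda\mid\text{first arm}]$. Hence $\E_\delta[Y^\lambda]\to\E[Y^\lambda]$, as required. Now b) follows from the existence of the limits defining $G$ \cite{AKL,LW}.

a) For $N=1$, the case $n=1$ of \cite[Theorem 1]{MZ} gives $\P[\dist(z,\gamma)<\epsilon]\lesssim(\epsilon/l)^{2-d}$ with $l=\min(r,\sqrt{D_1})$. Here $y=1-r$ satisfies $y/l\le S_1/r$.

For $N=2$, map to the upper half-plane, with the curve running from $0$ to $\infty$. Let $z_1,z_2$ be the images of $0,z$, and let $y=\Imm z_2$. In the two-point bound of \cite[Theorem 1.1]{RZ1}, the factor of $z_1$ is comparable to the probability of the conditioning event. So $\P_\delta[\dist(z_2,\gamma)<\epsilon]\lesssim(\epsilon/l)^{2-d}$ with $l=\min(|z_2|,|z_2-z_1|)$. Moreover,
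$$\frac y{|z_2|}=\frac{(1-r^2)|X_1-X_2|}{2\sqrt{D_1D_2}}\le\frac{S_1+S_2}2,\qquad\frac y{|z_2-z_1|}=\frac{S_2}{2r}.$$
In both cases the curve comes within $\epsilon y$ of the point with probability $\lesssim(\epsilon\sum S_j/r)^{2-d}$, for all $\epsilon>0$. Small $\epsilon$ gives the first claim, by Koebe's theorem. Large $\epsilon$ gives the second.

c) Let $\lambda\ge0$ and $\Phi=\E[Y^\lambda]$. By the domain Markov property, $\cL_1\Phi=\lambda H_1^2\Phi$ in the sense of distributions (see e.g.\ \cite{Dub2} for this standard step). If $N=2$, the reversibility of chordal SLE \cite{Zhan,MS} and the convergence above show that $\Phi$ is symmetric, which gives the second equation. So $\Phi$ solves (\ref{eq:Phi}), and off the diagonal it agrees almost everywhere with a smooth solution. It agrees everywhere, because $\Phi$ is continuous in $z$, and because for $N=2$ the gap $x_1-x_2$ has a density at positive times. By It\^o's formula and a), $\Phi=\lim\Phi^{r'}$. Both sides are holomorphic in $\lambda$ near $0$.
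\end{proof}

\section{A reflection identity}
By Lemma \ref{lem:gauge}, $A_\mu(a)=A_\mu(1-g\nu-a)$. We now find a second reflection. Put
$$\ha a=1-g(\nu-N)-a,\qquad\til a=a'^*=1-g(\nu-\tfrac N2)-a,\qquad U_\mu(a)=\frac{w_\mu(\til a+\omega,\til a-\omega)}{w_\mu(a,a)}.$$
Let $\mathcal S$ be the strip of real pairs with $\nu>\nu_1$ and $|a-\frac{1-g\nu}2|<3Ng$. For large $\nu_1$, the numbers $a$, $\ha a$, $\til a$ and $\til{\ha a}$ all lie in $(1-g\nu,0)$ on $\mathcal S$, and so they give points of $\mathcal U$. If $\nu_1$ is also large in terms of $\mu$, then $U_\mu$ is holomorphic and nonzero near $\mathcal S\times\{0\}$.

\begin{theorem}\label{thm:reflect}
For $(\nu,a)\in\mathcal S$ and generic $(\kappa,\omega)$ with $\omega$ small,
$$U_\mu(a)A_\mu(a)=U_\mu(\ha a)A_\mu(\ha a).$$
\end{theorem}
\begin{proof}
By continuity we may assume that $a,\ha a\notin\Z\cup(\Z+g)$. Let $U(a)$ be the operator that multiplies $J_\mu$ by $U_\mu(a)$. These numbers are finite and grow at most polynomially in $\mu$. By (\ref{eq:kadell}), with $c=\mu_j-(j-1)g$,
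$$(c+a)(c+a'+\omega)\,U_{\mu+e_j}=(c+a^*)(c+a'^*+\omega)\,U_\mu.$$
By Lemma \ref{lem:matrix}, $U(a)$ therefore maps solutions of $\mathbf S(a,a')$ to solutions of $\mathbf S(a^*,\til a)$. By definition it maps $f_{a,a}$ to $f_{\til a+\omega,\til a-\omega}$.

Let $s=\ha a-a$ and $\ell(a)=\lambda+Na$. One checks that
$$\ha a^*=a^*-s,\qquad\til{\ha a}=\til a-s,\qquad\ell(\til a)=\ell(a),\qquad\ell(\ha a)=\ell(a)-Ns,$$
and that $s$ is the number which Lemma \ref{lem:gauge} assigns to $\mathbf S(a^*,\til a)$.

Let $\Psi^{a,r'}$ solve $\mathbf S(a,a')$ with data $(1-r'^2)^{\ell(a)}f_{a,a}$ at $r'$. For each $p>0$,
\begin{equation}\label{eq:data}
\big(|1-X_j|^2/D_j\big)^p=1+O(S_j),\qquad r\ge1/2,
\end{equation}
since $r|1-X_j|^2=D_j-(1-r)^2$. Taking $p=-a$, we see that $\Psi^{a,r'}\to\Psi^a$ as $r'\to1$. The same holds for $\ha a$. By Lemma \ref{lem:system}, the convergence at fixed $r$ holds in every $\mathcal H^m$.

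Now compare the two functions
$$U(a)\Psi^{a,r'}\qquad\text{and}\qquad\prod_jH_j^{s}\cdot U(\ha a)\Psi^{\ha a,r'}.$$
Both solve $\mathbf S(a^*,\til a)$, and by Lemma \ref{lem:system} they are the bounded solutions with their continuous data. Apply to both the substitution (\ref{eq:gauge}) with $\til a$ in place of $a$. We have $\til a'=a^*$, and $\mathbf S(a^*,\til a)$ differs from $\mathbf S(\til a,a^*)$ only by the potential $i\omega(a^*-\til a)\sum D_j'$. So for small $\omega$ the resulting equation is covered by Lemma \ref{lem:stable}. The two sets of data become
$$\chi\prod_j\big(|1-X_j|^2/D_j\big)^{-\til a}\qquad\text{and}\qquad\chi\prod_j\big(|1-X_j|^2/D_j\big)^{-(\til a-s)},$$
with the same bounded function $\chi$. By (\ref{eq:data}) they differ by $O(\sum S_j)$. Letting $r'\to1$ gives
$$U(a)\Psi^a=\prod_jH_j^s\cdot U(\ha a)\Psi^{\ha a}.$$
It remains to compare amplitudes.
\end{proof}

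\begin{lemma}\label{lem:Csym}
We have $C_k(a)=C_k(1-g\nu-a)$ and $U_k(a)C_k(a)=U_k(\ha a)C_k(\ha a)$.
\end{lemma}
\begin{proof}
The first reflection exchanges $b-ba$ with $\nu+ba$, and $b-2ba$ with $2\nu-b+2ba$. So it permutes the factors of (\ref{eq:C}).

By (\ref{eq:barnes}), $\prod_{j=0}^{N-1}\Gamma(y+jg)$ is a constant times $g^{Ny}\cG(by+N)/\cG(by)$. Use this in $U_k$, where the powers of $g$ cancel, and note that $b(1-\til a)=\nu-\frac N2+ba$. Up to a factor independent of $a$, we find that $U_k(a)C_k(a)$ equals
$$\frac{\cG(N+b-ba\pm bk)\,\cG(\nu+ba\pm bk)\,\cG(\frac N2+b-ba\pm b(k+\omega))\,\cG(\nu-\frac N2+ba\pm b(k+\omega))}{\cG(N+b-2ba)\,\cG(2\nu-N-b+2ba)}.$$
Since $b\ha a=N+b-\nu-ba$, the second reflection exchanges these factors in pairs.
\end{proof}

\section{Selberg integrals}
Put $C_\mu=C_k$ if $\mu=(k,\dots,k)$, and $C_\mu=0$ otherwise.

\begin{lemma}\label{lem:selberg}
Let $a=-m$, where $m>\max_j|\mu_j|$ is an integer, and let $\nu>2bm+2$. Then $A_\mu=C_\mu$ for generic $(\kappa,\omega)$ with $\omega$ small.
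\end{lemma}
\begin{proof}
Put $n=2m$, $\beta=\nu-bn>2$ and $r=e^{-y}$. Let $\mathcal I$ be the integral, over $-y<s_1<\dots<s_n<y$, of
$$\prod_{j,l}2\sin\frac{x_j+is_l}2\ \prod_le^{b\omega s_l}\Big(4\sinh\frac{y-s_l}2\sinh\frac{y+s_l}2\Big)^{\beta-1}\prod_{l<l'}\Big(2\sinh\frac{s_{l'}-s_l}2\Big)^{2b}.$$
We claim that
\begin{equation}\label{eq:DF}
\Phi^a=(2\sinh y)^{-n(2\nu-1-b-bn)}\prod_j(D_j/r)^{-m}\ \mathcal I/I_n(\beta,\beta).
\end{equation}

\textbf{The equation:} Give points $w_l$ charges $\rho_l$, let $h(\rho)=\rho(\rho+4-\kappa)/(4\kappa)$, and put
$$Z=\exp\Big(-\frac{i\omega}4\sum_l\rho_lw_l\Big)\prod_{l<l'}\Big(\sin\frac{w_l-w_{l'}}2\Big)^{\rho_l\rho_{l'}/(2\kappa)}.$$
If $\rho_j=2$, the addition formula for the cotangent gives the usual Coulomb gas identity
$$\Big[\frac\kappa2\pa_{w_j}^2+\sum_{l\ne j}\Big(\cot\frac{w_l-w_j}2\,\pa_{w_l}-\frac{h(\rho_l)}{2\sin^2\frac{w_l-w_j}2}\Big)\Big]Z=-\Big(\frac{\kappa\omega^2}8+\frac{(\sum\rho_l)^2-4}{8\kappa}\Big)Z.$$
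Let $Z_0$ have charges $2$ at the points $-x_j$ and $2(\nu-1)$ at $\pm iy$. Let $Z_n$ have charges $2$ at $-x_j$, $2(\nu-1)-m\kappa$ at $\pm iy$, and $\kappa$ at each $is_l$. The total charges agree, so the constants on the right agree.

Since $h(\kappa)=1$, the terms of the points $is_l$ are total derivatives. They disappear on integration, because the integrand vanishes on the boundary of the simplex. Conjugation by $Z_0$ produces the drift of $\cL_j$, and the weights $h$ of $Z_n$ and $Z_0$ at $\pm iy$ differ by $-\lambda/2$. Hence $(\sinh y)^{-\lambda}\int Z_n/Z_0$ solves $\cL_j\Phi=\lambda H_j^2\Phi$ for each $j$. This function is a constant times the right side of (\ref{eq:DF}).

\textbf{The boundary values:} Take $x_j\in[0,2\pi]$ and $y\le1$. Each ratio $2\sin\frac{x_j+is_l}2/\sqrt{D_j/r}$ has modulus at most $1$ and equals $1+O(S_j)$. Rescaling $[-y,y]$ to $[0,1]$, we see that the right side of (\ref{eq:DF}) is $1+O(\sum S_j)$. This proves (\ref{eq:DF}). Equivalently,
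$$\Psi^a=(2\sinh y)^{-\sigma}\,\mathcal I/I_n(\beta,\beta),\qquad\sigma=2m(\nu-1-bm)+Nm.$$

\textbf{The amplitudes:} We may replace $2\sinh y$ by $e^y$. Let $t_0,\dots,t_n$ be the gaps between $-y,s_1,\dots,s_n,y$, so that $\sum t_l=2y$. Write each sine as a sum of two exponentials. Then $e^{-\sigma y}\mathcal I$ is a finite sum of monomials in $X$ times integrals
$$\int_{\sum t_l=2y}e^{-\sum_l\beta_lt_l}\,P(e^{-t_0},\dots,e^{-t_n}).$$
Here $P$ is a product of positive powers of factors $1-\xi_l\cdots\xi_{l'}$, so its Taylor coefficients $P_v$, $v\in\Z_{\ge0}^{n+1}$, are absolutely summable. To find $\beta_{m+k}$, place $m+k$ points at $-y$ and $m-k$ points at $y$. This gives $2\beta_{m+k}=E_k$ if the larger exponential was chosen in every sine. Each other choice adds a positive integer.

The Laplace transform of such an integral in the variable $2y$ is
$$\sum_vP_v\prod_l(s+\beta_l+v_l)^{-1}.$$
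So only the exponents $E_k+\Z_{\ge0}$ occur, and $A_\mu=0$ unless $\mu=(k,\dots,k)$. The exponent $E_k$ arises from a single term, whose monomial is $(-1)^{Nk}(X_1\cdots X_N)^k$. Its coefficient is the residue at $s=-\beta_{m+k}$, which is meromorphic in $\omega\in\mathbb C$.

We compute this residue for $\omega$ near $-2k$. There $\Ree\beta_l>\Ree\beta_{m+k}$ for $l\ne m+k$, so the residue is the convergent integral obtained by letting $t_{m+k}=\infty$. This integral factors into the two groups of points. With $\xi=e^{s-y}$ in one group and $\xi=e^{-s-y}$ in the other, we get
$$A_k=(-1)^{Nk}\,\frac{I_{m-k}\big(\frac N2+b(1+2k+\omega),\beta\big)\ I_{m+k}\big(\frac N2+b(1-2k-\omega),\beta\big)}{I_{2m}(\beta,\beta)}.$$
By (\ref{eq:selberg}), this is (\ref{eq:C}) at $a=-m$.
\end{proof}

\begin{theorem}\label{thm:amp}
For generic $(\kappa,\omega)$ and $(\nu,a,\omega)$ near $\mathcal U\times\{0\}$, the expansion of $\Psi^a$ at $r=0$ is $\sum_kC_k\Psi_k$.
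\end{theorem}
\begin{proof}
Fix $\mu$ and an irrational $\kappa$. The difference $A_\mu-C_\mu$ is meromorphic at $\omega=0$, with a pole whose order is bounded in terms of $\mu$. Its Laurent coefficients are holomorphic in $(\nu,a)$ near $\mathcal U$. Let $\mathcal Z$ be their common zero set in $\mathcal U$.

By Lemma \ref{lem:selberg} and analyticity, $\mathcal Z$ contains $\mathcal U\cap\{a=-m\}$ for all large integers $m$. The composition of our two reflections is $a\mapsto a+Ng$. By Theorem \ref{thm:reflect} and Lemma \ref{lem:Csym}, this shift preserves $\mathcal Z$ within $\mathcal S$. A line $a=\mathrm{const}$ meets $\mathcal S$ in a segment, and the shifted segment overlaps the corresponding segment of the shifted line. By analyticity and induction, $\mathcal Z$ contains the segments $a=-m+jNg$ for all large $m$ and all $j\ge0$, at least where $\nu$ is large.

Since $g$ is irrational, these segments are dense in an open subset of $\mathcal S$. As $\mathcal U$ is connected, the Laurent coefficients vanish identically. So $A_\mu=C_\mu$ for all $\mu$.
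\end{proof}

\section{Convergence of the expansion}
In this section $\omega=0$ and $\kappa\in(0,8)$ is arbitrary. Let $T$ be the substitution $\log r\mapsto\log r-2\pi i$, and let
$$Q_L(\zeta)=\prod_{|k|\le L}(\zeta-e^{-2\pi iE_k}),\qquad E_k=\kappa k^2/2.$$

\begin{theorem}\label{thm:conv}
Let $\Psi$ be locally bounded for $0<r<1$ and solve (\ref{eq:Psi}) off the diagonal. Let $F$ be its expansion at $r=0$. Suppose that for every $L$, the series $Q_L(T)F$ has no exponent below $E_{L+1}$. Then $F$, summed as in Section \ref{sec:ell}, converges to $\Psi$ at every point off the diagonal.
\end{theorem}

\no{\bf Remark.} A term-by-term bound meets small denominators. We avoid them by applying $Q_L(T)$, which removes the first blocks and costs only a factor $e^{CL}$.

\begin{proof}
\textbf{Normal form:} Change variables by (\ref{eq:ell}), and multiply (\ref{eq:Psi}) by $\vartheta^2$. By (\ref{eq:jacobi}), the equation becomes
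$$\tfrac{Ng}2q\pa_q\Psi-\cA\Psi+\nabla W\cdot\nabla\Psi+V_0\Psi=0,$$
where $\cA$ and $\nabla$ now act in $u$. Indeed, the cotangent terms contribute $2g\log(\sin\frac{x_1-x_2}2/\sin\frac{u_1-u_2}2)$ to $W$. Every other coefficient of $\pa_{u_j}$ is an odd periodic function of $u_j$ alone, and so has a periodic primitive. By Section \ref{sec:ell}, $W$ and $V_0$ are smooth and symmetric in $u$, holomorphic in $|q|<1$, and zero at $q=0$. Put $q=e^{-\tau}$, $\Theta=e^{W/2}\Psi$ and $\mathcal B=\frac{2b}N\cA$. Then
\begin{equation}\label{eq:normal}
\pa_\tau\Theta=-\mathcal B\Theta+V(\tau)\Theta,\qquad V=\sum_{n\ge1}e^{-n\tau}V_n,
\end{equation}
where the series of multiplication operators converges in norm for $\Ree\tau>0$. As in Lemma \ref{lem:system}a), this holds in $\mathcal H$.

\textbf{Continuation:} Fix a small $\tau_0>0$, on which constants may depend. The operator $\mathcal B$ is self-adjoint and nonnegative. So Duhamel's formula extends $\Theta$ holomorphically to $\Ree\tau>0$, with $\|\Theta(\tau)\|\lesssim e^{C|\Imm\tau|}$ for $\Ree\tau\ge\tau_0$. Thus $T$ acts on solutions, by $\tau\mapsto\tau+2\pi i$. In particular $h=Q_L(T)\Theta$ solves (\ref{eq:normal}), and $\|h(\tau_0)\|\le e^{CL}$.

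The transform $\ha\Theta(s)=\int_0^\infty e^{-s\tau}\Theta(\tau_0+\tau)d\tau$ satisfies
$$(s+\mathcal B)\ha\Theta(s)=\Theta(\tau_0)+\sum_{n\ge1}e^{-n\tau_0}V_n\ha\Theta(s+n).$$
So it is meromorphic in $\mathbb C$, with values in the domain of $\mathcal B$, and it is $O(1/|s|)$ in $\mathcal H$ for large $|s|$ in any right half-plane. Its principal parts correspond to the terms of $e^{W/2}F$. This can be checked on each $J_\mu(u)$, because the change of variables is analytic in $r$, with trigonometric polynomials as Taylor coefficients.

By Cauchy's theorem, the transform of $T^j\Theta$ is $e^{2\pi ijs}\big(\ha\Theta(s)-\int_0^{2\pi ij}e^{-s\tau}\Theta(\tau_0+\tau)d\tau\big)$. Hence
\begin{equation}\label{eq:QL}
Q_L(e^{2\pi is})\ha\Theta(s)=\ha h(s)+Z_L(s),
\end{equation}
where $Z_L$ is entire, and bounded by $e^{CL}$ in any fixed strip $|\Imm s|\le M$.

\textbf{Decay of $h$:} By the hypothesis, $\ha h$ has no pole in $\Ree s>-E_{L+1}$. By the Paley--Wiener theorem, $e^{E\tau}h$ is square integrable for every $E<E_{L+1}$. To make this quantitative we use the Dirichlet quotient \cite{BT}. If $h\not\equiv0$, put $\Lambda=\langle\mathcal Bh,h\rangle/\|h\|^2$. Then
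$$\Lambda'=\frac{-2\|(\mathcal B-\Lambda)h\|^2+2\Ree\langle Vh,(\mathcal B-\Lambda)h\rangle}{\|h\|^2}\le\frac{\|V\|^2}2,\qquad\big|(\log\|h\|)'+\Lambda\big|\le\|V\|.$$
The total increase of $\Lambda$ after $\tau_0$ is thus bounded independently of $L$. The decay of $h$ forces $\Lambda\ge E_{L+1}-C$ at all times. Therefore
\begin{equation}\label{eq:decay}
\|h(\tau_0+\tau)\|\le e^{CL-(E_{L+1}-C)\tau},\qquad\tau\ge0.
\end{equation}

\textbf{Final estimate:} Fix $u$ off the diagonal. For any solution $\phi$ of (\ref{eq:normal}) and $\Ree\tau\ge2\tau_0$, Cauchy's estimate bounds $\|\mathcal B\phi(\tau)\|$ by $C\|\phi(\tau-\tau_0)\|$. Since $N\le2$, interior elliptic regularity gives the same bound for $|\phi(\tau,u)|$. So the growth bound, (\ref{eq:QL}) and (\ref{eq:decay}) all hold for the scalar function $f(\tau)=(e^{-W/2}\Theta)(2\tau_0+\tau,u)$. The principal parts of $\ha f$ correspond to the terms of $F$.

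Turning the ray of integration to the vertical shows that $\ha f(s)=O(1/|s|)$ for $|\Imm s|\ge M$, if $M$ is large. Consider the segment $\Ree s=-R_L$, $|\Imm s|\le M$. A monic polynomial has maximum modulus at least $1$ on the unit circle, so $|Q_L(e^{-2\pi iR_L})|\ge1$. Also $|\rho\zeta-\zeta'|\ge\sqrt\rho\,|\zeta-\zeta'|$ when $|\zeta|=|\zeta'|=1$ and $\rho>0$. Thus $|Q_L(e^{2\pi is})|\ge e^{-CL}$ on the segment. As $E_{L+1}-R_L\to\infty$, (\ref{eq:QL}) and (\ref{eq:decay}) give $|\ha f|\le e^{CL}$ there for large $L$.

In the inversion formula for $f$, move the contour to this segment and the two horizontal rays running left from its ends. The residues crossed are the terms with exponents below $R_L$. For $\tau>0$ the remaining integral is $O(e^{CL-R_L\tau})$, which tends to $0$. Since $\tau_0$ was arbitrary, the proof is complete.
\end{proof}

\section{Main theorems}
\begin{proof}[Proof of Theorem \ref{thm:crad}]
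Let $\nu=1$, and fix $\kappa_0\in(0,8)$ and a real number $s$. Let $F_s(\kappa,\omega,a)$ be the finite sum of the terms of $\sum C_k\Psi_k$ whose exponents tend to $s$ as $(\kappa,\omega)\to(\kappa_0,0)$. For $a$ near $0$, Theorem \ref{thm:amp} and Lemma \ref{lem:system} express each Jack coefficient of $F_s$ as the integral of $r^{-s'}\ha\psi_\mu(s')/(2\pi i)$ over a small circle about $-s$. So $F_s$ converges, for every complex value of $\log r$, to the corresponding term of the expansion of $\Psi^a$ at $(\kappa_0,0)$.

By (\ref{eq:C}) and (\ref{eq:rec}), near $(4/\kappa_0,0)$ the function $\cG(b-2ba)\cG(2-b+2ba)F_s$ is holomorphic in $(g,\omega)$ and entire in $a$, apart from possible poles along finitely many lines in $(g,\omega)$. These lines have real coefficients and do not depend on $a$. The convergence shows that the poles are removable for $a$ near $0$, and hence for all $a$. So the limit series $F$ exists and is meromorphic in $a$. It has no pole in the connected region $\Ree\lambda>d-2$, and at most a simple pole at $a=1/2$.

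For generic parameters, $T-e^{-2\pi iE_k}$ annihilates $\Psi_k$. Passing to the limit, we see that $F$ satisfies the hypothesis of Theorem \ref{thm:conv}.

Define $\Psi$ by $\E[\Upsilon(z)^\lambda]=r^\lambda\prod H_j^{-a}\,\Psi$. By Lemma \ref{lem:SLE}a), it is holomorphic in $a$ for $\Ree\lambda>d-2$, and polynomially bounded as $r\to0$. By Lemma \ref{lem:SLE}c), it equals $\Psi^a$ for $a$ near $0$. By analytic continuation, it solves (\ref{eq:Psi}) and has the expansion $F$ throughout the region. Theorem \ref{thm:conv} now gives a).

For b), stop the whole-plane curve at an early time, and let $\phi$ map the remaining domain onto $\D$ with $\phi(0)=0$. The rest of the curve is a radial SLE. As the time tends to $-\infty$, the distortion theorem gives $\phi(z)\to0$ and $\phi(z)/\phi'(z)\to z$, uniformly in the past. For $N=1$ the estimates of Section 6 are uniform in $u$, so $\Psi\to C_0$ uniformly as $r\to0$. This gives $\E[\Upsilon(z)^\lambda]=C_0|z|^\lambda$. The formula for $G$ follows in the same way from Theorem \ref{thm:radial}, with Lemma \ref{lem:SLE}a) justifying dominated convergence. The proof of that theorem uses only part a).
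\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:radial} and \ref{thm:chordal}]
For $\nu=1$ we have
$$\lambda+2-d=(1-2a)\big(1+b(a-\tfrac12)\big),$$
so $\lambda\downarrow d-2$ as $a\uparrow1/2$. Let $\til G$ be the limit in Lemma \ref{lem:SLE}b). For $\lambda<0$,
$$\E[\Upsilon(z)^\lambda]=|\lambda|\int_0^\infty\P[\Upsilon(z)\le\epsilon]\,\epsilon^{\lambda-1}d\epsilon,\qquad\text{so}\qquad\frac{\lambda+2-d}{2-d}\,\E[\Upsilon(z)^\lambda]\to\til G.$$
By Lemma \ref{lem:SLE}a), the convergence is locally bounded, with a uniform polynomial bound as $r\to0$. Hence $r^{2-d}\prod H_j^{1/2}\,\til G$ solves (\ref{eq:Psi}) with $a=1/2$. Its expansion is the limit of $\frac{\lambda+2-d}{2-d}F$, and Theorem \ref{thm:conv} applies to it.

It remains to compute the constants. By (\ref{eq:barnes}), $\cG(x)\sim x$ as $x\to0$, so $(\lambda+2-d)/\cG(b-2ba)\to1/b$. Also $\cG(2-b)/\cG(2)=1/\Gamma(2-b)$ and $2-d=(2-b)/2$. So $\frac{\lambda+2-d}{2-d}C_k\to K_k$. This limit commutes with the limit in $(\kappa,\omega)$, by the joint holomorphy shown in the previous proof.
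\end{proof}

\end{document}
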